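\documentclass{amsart}
\usepackage{amssymb,amsthm,enumerate}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Hr}{\mathcal{H}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Pf}{\mathcal{P}_f}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}

\title{The limits of the recurrence criterion for amenability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how far the amenability criterion of Juschenko, Nekrashevych and de la Salle can be extended. It remains true for countable sets of singular points. It becomes false if recurrence of the orbital graphs is replaced by uniformly subexponential growth, even for groups without free subgroups. Its key tool has a converse: the wobbling group of a vertex-transitive graph acts extensively amenably if and only if the graph is recurrent. For $\Z^d$, $d\ge 3$, this was conjectured by Garban. We also construct actions of growth $O(r^{2+\epsilon})$ that are not extensively amenable, which answers a question of Juschenko, Matte Bon, Monod and de la Salle with the optimal exponent.
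\end{abstract}
\maketitle

\section{Introduction}

K.~Juschenko and N.~Monod~\cite{JM} obtained the first infinite finitely generated simple amenable groups by constructing an invariant mean on the finite subsets of an orbit. K.~Juschenko, V.~Nekrashevych and M.~de la Salle~\cite{JNS} showed that such a mean exists whenever the orbit is recurrent, and deduced a general criterion for amenability of groups of homeomorphisms. Existence of the mean was later named \emph{extensive amenability} and studied systematically in~\cite{JMMS}, where it was used to prove that groups of interval exchanges of rational rank at most two are amenable.

The natural next examples are interval exchanges of higher rank and automata of polynomial activity. Their orbital graphs may be transient, but they grow slowly. This led to the question whether recurrence can be replaced by polynomial, or even by uniformly subexponential, growth; see \cite[Question~1.11]{JMMS} and the discussion following it.

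In this paper we weaken one hypothesis of the criterion and show that these replacements for recurrence fail. Let $G$ and $H$ be groups of homeomorphisms of a space $\X$. The \emph{full group} $[[H]]$ consists of the homeomorphisms that agree locally with elements of $H$. The \emph{singular set} $\Sigma(g)$ of a homeomorphism $g$ consists of the points having no neighborhood on which $g$ agrees with an element of $H$. The \emph{group of germs} of $G$ at $x$ is formed by the germs at $x$ of the elements fixing $x$. The \emph{orbital graphs} of $G$ are the Schreier graphs of its orbits.

\begin{theorem}\label{th:countable}
Let $\X$ be compact Hausdorff and let $G$ be finitely generated. Then $[[G]]$ is amenable provided that
\begin{enumerate}
\item $[[H]]$ is amenable;
\item $\Sigma(g)$ is at most countable for all $g\in G$;
\item all orbital graphs of $G$ are recurrent;
\item all groups of germs of $G$ are amenable.
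\end{enumerate}
\end{theorem}

With ``finite'' in condition (2), this is \cite[Theorem~1.1]{JNS}, and we deduce it from that paper by a short transfinite induction. Our two main results concern condition~(3).

\begin{theorem}\label{th:group}
There is a group $G$ of automorphisms of a locally finite rooted tree, generated by two finite subgroups, with the following properties. Here $\X$ is the boundary of the tree and $H$ is the group of finitary automorphisms.
\begin{enumerate}[(a)]
\item The group $[[H]]$ is locally finite, the sets $\Sigma(g)$, $g\in G$, are finite, and the groups of germs of $G$ are finite.
\item The balls in the orbital graphs satisfy $\lim_{r\to\infty}\frac1r\log\sup_{x\in\X}|B(x,r)|=0$.
\item The group $G$ is not amenable, and has no non-abelian free subgroups.
\end{enumerate}
\end{theorem}

For the key tool of~\cite{JNS} we find the exact threshold, both among growth exponents and among vertex-transitive graphs. The \emph{wobbling group} $W(\Gamma)$ of a connected graph $\Gamma$ is the group of permutations of its vertices that have bounded displacement.

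\begin{theorem}\label{th:wobbling}
\leavevmode
\begin{enumerate}[(a)]
\item Let $\Gamma$ be a connected locally finite vertex-transitive graph. The action of $W(\Gamma)$ on $\Gamma$ is extensively amenable if and only if $\Gamma$ is recurrent.
\item For every $\epsilon>0$ there is a transitive action of a finitely generated group that is not extensively amenable and whose Schreier graph satisfies $\sup_x|B(x,r)|=O(r^{2+\epsilon})$.
\end{enumerate}
\end{theorem}

One cannot take $\epsilon=0$, since graphs of quadratic growth are recurrent. Part~(b) answers \cite[Question~1.11]{JMMS}. Part~(a) answers \cite[Question~1.2]{JS} for all Cayley graphs. The case of $\Z^d$, $d\ge3$, was left open there, and the negative answer was conjectured by C.~Garban~\cite{Garban}.

Two partial converses to the recurrence criterion were known. By \cite[Theorem~2.8]{JNS}, transience excludes almost invariant vectors of product form. Garban showed, using the stirring process, that transience excludes a stronger ``diffuse'' version of extensive amenability, which involves measures on $W(\Gamma)$ with uncountable support. Extensive amenability itself was known to fail for $W(\Gamma)$ when $\Gamma$ contains a binary tree~\cite{JS}, and for a piecewise projective group~\cite[Section~6]{JMMS}. The recent proof that Thompson's group $F$ is not amenable~\cite{OpenAI,KL} adds its action on the dyadic rationals, which has exponential growth. To our knowledge no example of subexponential growth was known.

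Two stronger statements remain open. We do not know whether Theorem~\ref{th:wobbling}(a) holds for all graphs of bounded degree, nor whether the growth in Theorem~\ref{th:group} can be made polynomial. In particular, we do not decide amenability of the group of interval exchanges.

Section~\ref{s:sets} contains the proof of Theorem~\ref{th:wobbling}, and Section~\ref{s:countable} that of Theorem~\ref{th:countable}. The group of Theorem~\ref{th:group} is constructed in Section~\ref{s:example}. The three sections can be read independently.

\section{Extensively amenable and transient $G$-sets}\label{s:sets}

\subsection{Extensively amenable actions}

We write $\Pf(X)$ for the set of finite subsets of $X$.

\begin{defi}
An action of $G$ on $X$ is \emph{extensively amenable} if $\Pf(X)$ carries a $G$-invariant mean that gives weight $1$ to $\{A:A\supset K\}$ for every $K\in\Pf(X)$.
\end{defi}

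An extensively amenable action on a non-empty set is amenable. An action is extensively amenable if and only if every finitely generated subgroup acts extensively amenably on each of its orbits; see \cite[Lemmas~2.1 and~2.2]{JMMS}. Transitive actions with recurrent Schreier graphs are extensively amenable by \cite[Theorem~1.2 and Lemma~2.7]{JNS}.

We will use the following obstruction.

\begin{lemma}\label{lem:spectral}
Let $\mu_1,\mu_2,\mu_3$ be finitely supported symmetric probability measures on a group $G$ acting on $X$. Suppose that sets $\B_{ij}\subset\Pf(X)$ and numbers $n_j,q_j$ satisfy $\sum_j2^{n_j}\sqrt{q_j}<1/3$ and
\[\mu_i^{*n_j}\{g:gA\in\B_{ij}\}\le q_j\qquad\text{for all $i,j$ and all $A\in\Pf(X)$.}\]
If the action is extensively amenable, then every $K\in\Pf(X)$ is contained in a finite set that belongs to none of the $\B_{ij}$.
\end{lemma}

\begin{proof}
Let $P_i$ be the Markov operator of $\mu_i$ on $\ell^2(\Pf(X))$. Its matrix is symmetric and stochastic, so Jensen's inequality gives
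\[\|1_{\B_{ij}}P_i^{n_j}\eta\|^2\le\sum_{A'\in\B_{ij}}\sum_AP_i^{n_j}(A',A)|\eta(A)|^2\le q_j\|\eta\|^2.\]

Fix $\epsilon>0$. The invariant mean is a weak$^*$ limit of probability measures on $\{A:A\supset K\}$. Applying Day's convexity argument and taking square roots, we get a unit vector $\xi$ supported on this set with $\|P_i\xi-\xi\|\le\epsilon$ for $i=1,2,3$. Let $\xi_i$ be the projection of $\xi$ onto the spectral subspace of $P_i$ for $[1/2,1]$. Then $\|\xi-\xi_i\|\le2\epsilon$, and for every $n$ we have $\xi_i=P_i^n\eta$ for some $\eta$ with $\|\eta\|\le2^n$. If the sets $\B_{ij}$ covered the support of $\xi$, we would have
\[1=\|\xi\|\le\sum_{i=1}^3\Bigl(2\epsilon+\sum_j\|1_{\B_{ij}}\xi_i\|\Bigr)\le6\epsilon+3\sum_j2^{n_j}\sqrt{q_j},\]
which is false for small $\epsilon$.
\end{proof}

\subsection{Subdivided binary trees}

Let $0<\alpha<1$ and $\ell_n=\lceil2^{\alpha n}\rceil$. In the rooted tree of finite binary words, replace the edge joining a word $w$ of length $n$ to its parent $w^-$ by a path with $\ell_n$ edges. We call this path the \emph{branch} of $w$, and $n$ its \emph{generation}. Denote the resulting tree by $T_\alpha$.

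\begin{theorem}\label{th:tree}
Let $\Gamma$ be a connected graph of bounded degree. Suppose that there is a Lipschitz map $f\colon T_\alpha\to\Gamma$ whose fibers have at most $C$ elements. Then some finitely generated subgroup of $W(\Gamma)$ does not act extensively amenably on $\Gamma$.
\end{theorem}

The idea is that a unit flow to infinity has flux $1$ out of every finite set containing its sources. If the two ends of each edge of a matching are exchanged at random, the flux through the matching becomes small. Pairwise independent exchanges suffice for this, and they can be produced by a random word of logarithmic length. We do so by moving the two ends along paths that spell a prescribed word, as in the free groups of wobblings of~\cite{vD,EM}. Only the paths spelling the right word are useful, so the flow has to be chosen depending on the set.

\begin{proof}
Put
\[k=2^{20},\qquad M=\lceil1000/(1-\alpha)\rceil,\qquad m=5M,\qquad L_j=2^j.\]
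Below $j\ge j_0$, where $j_0$ is large, and we write $L$ for $L_j$ when $j$ is fixed.

\emph{Links and their words.} \emph{Stage} $j$ consists of the branches of generations $ML<n\le2ML$. Cut each of them into paths, called \emph{links}, of length between $10CL$ and $20CL$. Denote the ends of a link $e$ by $e^-$ and $e^+$, where $e^-$ is closer to the root. The links are the edges of a forest of degree at most $3$, whose set of roots $K$ consists of the words of length $ML_{j_0}$. Color the links by $1,2,3$ so that links of the same color are disjoint. Stage $j$ has at most $\sum_{n\le2ML}4^n\le2^{mL}$ links, so we can give them pairwise distinct codes
\[c_e=(c_e(1),\ldots,c_e(L))\in(\mathbb{F}_2^m)^L.\]

A word over $\{1,\ldots,k\}$ is \emph{reduced} if its consecutive letters are different. A \emph{type} of stage $j$ is a triple of reduced words of length $2L$. There are at most $2^{120L}$ types. Let $I_j$ be the set of integers in $(ML-120L,ML]$; these sets are pairwise disjoint. Fix a surjection from $\{0,1\}^{I_j}$ onto the set of types. If a link $e$ of stage $j$ and color $i$ lies on the branch of $w$, then the digits of $w$ in the positions $I_j$ determine a type. The $i$th word of this type is called the \emph{word of $e$}.

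\emph{The action.} The \emph{ladder} of $e$ is the set of triples $(e,t,\pm)$ with $0\le t\le2L$. Let $X$ be the union of all ladders, in which $(e,0,\pm)$ is identified with $e^\pm$. Ladders of the same color are disjoint. For $1\le r\le k$ and $v\in\mathbb{F}_2^m$ define permutations $a_{i,r}$ and $b_{i,v}$ of $X$ as follows. On the ladder of each link $e$ of color $i$, with word $u_1\ldots u_{2L}$,
\begin{itemize}
\item $a_{i,r}$ exchanges $(e,t-1,\pm)$ and $(e,t,\pm)$ whenever $u_t=r$;
\item $b_{i,v}$ exchanges $(e,t,-)$ and $(e,t,+)$ whenever $t>L$ and $\langle v,c_e(t-L)\rangle=1$.
\end{itemize}
All other points are fixed. These permutations have order at most two, and $v\mapsto b_{i,v}$ is a homomorphism. Let $G$ be the group they generate.

Let us embed $X$ into $\Gamma$. Divide the interior vertices of $e$ into consecutive intervals of nearly equal size, numbered $0,\ldots,2L$ from $e^-$ to $e^+$. Each has between $3C$ and $10C+1$ vertices. Assign $(e,t,-)$ to interval number $t$, and $(e,t,+)$ to interval number $L+|L-t|$. A common end of several links is assigned in only one of them. Every interval receives at most three points. We can therefore give each $x\in X$ a set $\beta(x)$ of $C$ vertices of its interval, so that these sets are pairwise disjoint.

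The union of any $s$ of the sets $f(\beta(x))$ has at least $s$ elements. By Hall's theorem there is an injection $X\to\Gamma$ sending each $x$ into $f(\beta(x))$. Points exchanged by a generator are assigned to intervals at a uniformly bounded distance in $T_\alpha$. Hence, extending the generators by the identity, we get $G\le W(\Gamma)$. It remains to prove that the action of $G$ on $X$ is not extensively amenable.

\emph{Flows.} A \emph{selection} is a map $\sigma\colon\bigcup_jI_j\to\{0,1\}$. It determines a type at every stage. Consider the random infinite binary sequence that agrees with $\sigma$ and has independent uniform digits elsewhere. For a link $e$ on the branch of $w$, let $\theta_\sigma(e)$ be the probability that this sequence begins with $w$. Then $\theta_\sigma$ is a unit flow from $K$ to infinity. Define
\[\Phi^\sigma_{ij}(A)=\sum_{e\text{ of color }i\text{ and stage }j}\theta_\sigma(e)\bigl(1_A(e^-)-1_A(e^+)\bigr).\]
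Conservation of the flow gives
\begin{equation}\label{eq:flux}
\sum_{i,j}\Phi^\sigma_{ij}(A)=1\qquad\text{for every $\sigma$ and every finite $A\supset K$.}
\end{equation}

The restriction of $\theta_\sigma$ to stage $j$ depends only on the digits of $\sigma$ in $I_{j_0}\cup\dots\cup I_{j+1}$, and there are fewer than $480L$ of them. In generation $n$ of this stage the flow through each branch is at most $2^{480L-n}$, and these flows sum to $1$. Consequently, if $j_0$ is large,
\begin{equation}\label{eq:energy}
\sum_{e\text{ of stage }j}\theta_\sigma(e)^2\le\sum_{n>ML}\ell_n2^{480L-n}\le2^{-500L}.
\end{equation}

Call a reduced word $u$ of length $2L_j$ \emph{good} for $(A,i,j)$ if $|\Phi^\sigma_{ij}(A)|\le2^{-L_j}$ for every selection $\sigma$ whose type at stage $j$ has $i$th word $u$. Let $\B_{ij}$ be the set of all $A\in\Pf(X)$ for which no word is good. Let $\mu_i$ be the law of $b_{i,v}a_{i,r}b_{i,v'}$, where $v,r,v'$ are independent and uniform. This measure is symmetric.

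\begin{lemma}\label{lem:good}
For every $A\in\Pf(X)$ we have $\mu_i^{*4L_j}\{g:gA\in\B_{ij}\}\le2^{1-16L_j}$.
\end{lemma}

\begin{proof}
Put $n=4L$. An element with law $\mu_i^{*n}$ can be written as
\[g=b_{i,v_0}a_{i,r_1}b_{i,v_1}\cdots a_{i,r_n}b_{i,v_n}\]
with independent uniform $r_s$ and $v_s$. Read $r_1,r_2,\ldots,r_n$, cancelling equal adjacent letters. Given the previous letters, each letter causes a cancellation with probability at most $1/k$. Outside an event of probability $2^{4L}k^{-L}=2^{-16L}$ there are fewer than $L$ cancellations, and then some prefix reduces to a word $u$ of length exactly $2L$. Condition on such $r_1,\ldots,r_n$ and fix $u$. We show that $u$ is likely to be good for $(gA,i,j)$.

Let $e$ be a link of color $i$ and stage $j$ with word $u$. To compute $g^{-1}(e^\pm)$ we apply $b_{i,v_0},a_{i,r_1},b_{i,v_1},\ldots$ in this order. After $a_{i,r_s}$ the images of $e^-$ and $e^+$ have a common middle coordinate $t_s$, where $t_0=0$. It depends only on $u$ and on the reduced form of $r_1\ldots r_s$, and equals $2L$ when that form is $u$. Since $|t_s-t_{s-1}|\le1$, the sequence $(t_s)$ takes all the values $0,\ldots,2L$. We have
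\[1_{gA}(e^-)-1_{gA}(e^+)=(-1)^{\varepsilon_e}\bigl(1_A(e,t_n,-)-1_A(e,t_n,+)\bigr),\]
where
\[\varepsilon_e=\sum_{s:\,t_s>L}\langle v_s,c_e(t_s-L)\rangle.\]

If $e\ne e'$ are two such links, then $c_e\ne c_{e'}$, so $\varepsilon_e+\varepsilon_{e'}$ is a non-zero linear form in $(v_0,\ldots,v_n)$. The random signs $(-1)^{\varepsilon_e}$ are therefore orthonormal. Suppose that the type of $\sigma$ at stage $j$ has $i$th word $u$. Then only links with word $u$ contribute to $\Phi_{ij}^\sigma$, and \eqref{eq:energy} gives $\mathbb{E}\,\Phi^\sigma_{ij}(gA)^2\le2^{-500L}$. There are at most $2^{480L}$ different functions $\Phi_{ij}^\sigma$. By Chebyshev's inequality, $u$ fails to be good with probability at most $2^{480L}2^{2L}2^{-500L}\le2^{-16L}$.
\end{proof}

Suppose that the action is extensively amenable. Lemma~\ref{lem:spectral} applies with $n_j=4L_j$ and $q_j=2^{1-16L_j}$. It gives a finite set $A\supset K$ that has a good word $u_{ij}$ for all $i$ and $j$. Choose a selection $\sigma$ whose type at each stage $j$ is $(u_{1j},u_{2j},u_{3j})$. Then \eqref{eq:flux} yields $1\le3\sum_{j\ge j_0}2^{-L_j}<1$, a contradiction.
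\end{proof}

\subsection{Vertex-transitive graphs and polynomial growth}

We recall two facts about a connected locally finite vertex-transitive graph $\Gamma$. If $\Gamma$ is transient, then its balls satisfy $|B(r)|\ge cr^3$ for some $c>0$; see \cite[Sections~3 and~5]{Woess}. If $\Gamma$ is amenable, then $\mathrm{Aut}(\Gamma)$ is unimodular~\cite{SW}. In this case the mass transport principle holds: $\sum_yF(y,x)=\sum_yF(x,y)$ for every non-negative function $F$ invariant under the diagonal action of $\mathrm{Aut}(\Gamma)$; see \cite[Section~8.2]{LP}.

\begin{proposition}\label{pr:embedding}
If such a graph $\Gamma$ is transient and amenable, then there is a Lipschitz map $T_{3/4}\to\Gamma$ with fibers of bounded size.
\end{proposition}

\begin{proof}
A \emph{random $\ell$-path} from a vertex $y$ is obtained as follows. Follow a uniformly chosen geodesic of length $\ell$ from $y$, and let $y'$ be its end. Then choose a uniform point of $B(y',\ell)$ and go to it along a uniformly chosen geodesic. The path has length between $\ell$ and $2\ell$ and visits each vertex at most twice. It ends at any given vertex with probability at most $1/|B(\ell)|$. By mass transport, the probabilities that it visits a fixed vertex $x$, summed over all starting points $y$, total at most $2\ell+1$.

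For every binary word $w$ of length $n\ge1$, let $\gamma_w$ be a new random $\ell_n$-path from the end of $\gamma_{w^-}$ (from a fixed vertex if $n=1$). Let $n\ge2$, and condition on all $\gamma_v$ such that $v$ does not begin with $w^-$. The conditional probability that $\gamma_w$ visits $x$ is at most
\[\frac{2\ell_n+1}{|B(\ell_{n-1})|}\le C2^{-3n/2}\]
for a constant $C$.

Call two words \emph{related} if they are siblings or one is the parent of the other. Let $w_0,\ldots,w_4$ be distinct unrelated words with $2\le|w_0|\le\dots\le|w_4|$. No earlier word of this list begins with the parent of a later one. So the probability that the five paths have a common vertex is at most
\[(2\ell_{|w_0|}+1)\prod_{i=1}^4C2^{-3|w_i|/2}.\]
The sum of these bounds over all lists with $|w_0|=n$ is $O(2^n2^{3n/4}2^{-2n})=O(2^{-n/4})$. By the Borel--Cantelli lemma, almost surely only finitely many lists have a common vertex.

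A word is related to at most four others, so any $25$ words include five unrelated ones. It follows that almost surely the number of paths through a vertex is uniformly bounded. It remains to map the branch of $w$ along $\gamma_w$, from end to end, in steps of length $1$ or $2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:wobbling}]
The edges of a graph $\Gamma$ of bounded degree can be partitioned into finitely many matchings. Each matching defines an involution in $W(\Gamma)$. A finitely generated subgroup of $W(\Gamma)$ containing these involutions is transitive, and its Schreier graph is bi-Lipschitz equivalent to $\Gamma$.

(a) If $\Gamma$ is recurrent, then so are the orbital graphs of all finitely generated subgroups of $W(\Gamma)$, by \cite[Theorem~3.2]{Woess}. Hence the action is extensively amenable, as was observed in~\cite{JS}. If $\Gamma$ is not amenable, then the action of $W(\Gamma)$ is not even amenable. In the remaining case apply Proposition~\ref{pr:embedding} and Theorem~\ref{th:tree}.

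(b) Apply Theorem~\ref{th:tree} to $\Gamma=T_\alpha$ and add the involutions above to the generators. Generation $n$ of $T_\alpha$ ends at distance comparable to $2^{\alpha n}$ from the root, so the ball of radius $r$ about the root has $O(r^{1+1/\alpha})$ vertices. The same bound follows for centers within distance $2r$ of the root. Any other ball of radius $r$ meets a bounded number of generations and has $O(r)$ vertices. Choose $\alpha<1$ with $1+1/\alpha\le2+\epsilon$.
\end{proof}

\section{Groups of homeomorphisms with countable singular sets}\label{s:countable}

We use the groupoid form of the criterion. For a groupoid $\Hr$ of germs of homeomorphisms of $\X$, let $[[\Hr]]$ be the group of homeomorphisms all of whose germs lie in $\Hr$.

\begin{theorem}[{\cite[Theorem~3.1]{JNS}}]\label{th:JNS}
Suppose that $[[\Hr]]$ is amenable. Let $Q$ be generated by finitely many homeomorphisms of $\X$, each having only finitely many germs outside $\Hr$. If $Q$ has recurrent orbital graphs and amenable groups of germs, then $Q$ is amenable.
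\end{theorem}

This theorem is iterated finitely many times in \cite[Section~5]{JNS}. We iterate it along the Cantor--Bendixson derivatives of the singular sets. An induction on these derivatives was used for a different purpose in \cite[Section~2.3]{LMT}.

\begin{proof}[Proof of Theorem~\ref{th:countable}]
By compactness, every $f\in[[G]]$ is glued from finitely many elements of $G$. Hence the closed set $\Sigma(f)$ is countable, and $f$ has bounded displacement on the orbital graphs of $G$. Every finitely generated subgroup of $[[G]]$ therefore has recurrent orbital graphs. Its groups of germs embed into those of $G$, so they are amenable.

For an ordinal $\beta$, let $\Sigma^\beta(f)$ be the $\beta$th Cantor--Bendixson derivative of $\Sigma(f)$. Whether $x\in\Sigma^\beta(f)$ depends only on the germ of $f$ at $x$. Derivatives commute with finite unions of closed sets, so
\[\Sigma^\beta(f_1f_2)\subset\Sigma^\beta(f_2)\cup f_2^{-1}\Sigma^\beta(f_1),\qquad\Sigma^\beta(f^{-1})=f\Sigma^\beta(f).\]
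Thus the germs $(f,x)$ with $f\in[[G]]$ and $x\notin\Sigma^\beta(f)$ form a groupoid $\Hr_\beta$, and
\[[[\Hr_\beta]]=\{f\in[[G]]:\Sigma^\beta(f)=\emptyset\}.\]

We prove by induction that these groups are amenable. First, $[[\Hr_0]]\le[[H]]$. If $\beta$ is a limit ordinal, then $[[\Hr_\beta]]$ is the union of the preceding groups, by compactness. If $f\in[[\Hr_{\beta+1}]]$, then $\Sigma^\beta(f)$ is compact and discrete, hence finite. So Theorem~\ref{th:JNS} applies to $\Hr_\beta$ and any finitely generated subgroup of $[[\Hr_{\beta+1}]]$.

Every non-empty countable compact Hausdorff space has an isolated point. Consequently $[[G]]$ is the increasing union of the groups $[[\Hr_\beta]]$, and is amenable.
\end{proof}

\section{A non-amenable example}\label{s:example}

The group of Theorem~\ref{th:group} is generated by a finite group acting at the root and a finite group directed along a ray, like Grigorchuk's groups and the spinal groups of~\cite{BS}. We choose the action at each level so that every individual section of a word is short, while few letters of the directed group become adjacent in the sections. The first property gives subexponential growth of the orbits, and the second gives non-amenability.

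Throughout this section $D=(\Z/2\Z)^{12}$, and $F$ is the free group of rank two.

\subsection{Labelled graphs}

Let $A$ be a non-trivial finite $3$-group. Consider a finite set $X$ with a free action of $A$, and with an action of $D$ that fixes a point $o$ and is free on $X\setminus\{o\}$. Let $Y$ be the bipartite graph whose vertices are the $A$-orbits and the $D$-orbits, and in which $x\in X$ is an edge joining $Ax$ to $Dx$. The vertex $Do$ is its only leaf.

A \emph{labelling} is a map $\phi\colon X\to F$ whose values have length at most $1$. The \emph{label} of a path is the product, from right to left, of one factor for each step. The factor is $\phi(x)$ if the edge $x$ is crossed from $Ax$ to $Dx$, and $\phi(x)^{-1}$ otherwise.

A word $w=a_nd_n\cdots a_1d_1a_0$, with $a_i\in A$ and $d_i\in D$, is \emph{reduced} if all its letters, except possibly $a_0$ and $a_n$, are non-trivial. The \emph{trajectory} of $x\in X$ under such a word is the path that starts at $Ax$ and has the $2n$ edges
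\[x_1,\ d_1x_1,\ x_2,\ d_2x_2,\ \ldots,\ x_n,\ d_nx_n,\qquad\text{where }x_1=a_0x,\quad x_{i+1}=a_id_ix_i.\]
We say that it makes the \emph{turns} $d_1,a_1,d_2,\ldots,d_n$ at the times $1,\ldots,2n-1$. Away from the leaf, a turn is determined by the two edges involved. A trajectory backtracks only at the leaf, and different trajectories never use the same edge at the same step. An \emph{excursion} is the part of a trajectory between two consecutive visits to the leaf.

\begin{proposition}\label{pr:graph}
For every $A$ and every $\delta>0$ there exist $X$, $\phi$ and a constant $C$ such that the following holds for every reduced word with $n$ letters from $D$.
\begin{enumerate}[(a)]
\item On each trajectory, the number of visits to the leaf plus the number of steps with non-trivial label is at most $n/2+C$.
\item All the trajectories together contain at most $\delta n$ excursions with trivial label.
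\end{enumerate}
\end{proposition}

\begin{lemma}\label{lem:chord}
Let $s\ge4$. A path with trivial label and length at least $s$ has a subpath with trivial label and length in $[s/2,s]$.
\end{lemma}

\begin{proof}
Take a shortest subpath with trivial label and length at least $s/2$. It defines a closed walk, possibly with pauses, in the Cayley tree of $F$. Either this walk is a concatenation of two shorter closed walks, or deleting its first and last steps leaves a closed walk. By minimality, its length is less than $s$ in the first case and less than $s/2+2$ in the second.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:graph}]
Put $k=|A||D|$, and choose $p>0$ with $2k^5p^{1/16}<1$. Let $\nu$ be the measure on $F$ with mass $1-p$ at the identity and mass $p/4$ at each element of length one. By Kesten's theorem~\cite{Kesten}, convolution by $\nu$ has norm $\rho<1$ on $\ell^2(F)$. Choose an even integer $K>0$, then $\epsilon\in(0,1/100)$, and then an integer $r$, so that
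\[k^4\rho^{K/2}\le\rho,\qquad\rho^\epsilon\ge1/k,\qquad k^{7\epsilon}\rho^{1/2}<1,\qquad k^{2K}\rho^{\epsilon r/2}<1.\]
Let $\ell$ be a large integer and put $M=K\ell$. Choose $N\in[k^{3\ell},k^{4\ell}]$ divisible by $|A|$ and congruent to $1$ modulo $|D|$. Asymptotic statements below refer to $\ell\to\infty$.

\emph{The random graph.} Fix an $A$-set and a $D$-set of the required kind, each with $N$ elements, and call their elements half-edges. A bijection between them defines $X$ and $Y$. To \emph{switch} two edges is to exchange their $D$-halves. If the two edges are at distance greater than $\ell$, then every new cycle either is longer than $\ell$ or has the length of two old cycles combined. Only $o(N)$ edges lie within distance $\ell$ of a given edge.

Take a graph of maximal girth and, subject to this, with the fewest shortest cycles. If its girth were at most $\ell$, switching an edge of a shortest cycle with a distant edge would improve it. So graphs of girth greater than $\ell$ exist; this is the classical argument of~\cite{ES}. Choose $Y$ uniformly among them. Independently of $Y$, choose independent labels with law $\nu$. We use two estimates.
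\begin{enumerate}[(E1)]
\item Given that some at most $\sqrt N$ edges are present, two given unused half-edges are joined with conditional probability at most $2/N$. Indeed, in a graph where they are joined, their edge can be switched with at least $N/2$ distant edges other than the given ones. The result has girth greater than $\ell$ and determines the original graph and the switch.
\item Given $Y$ and all labels except those of $s$ edges of a simple path, the label of this path is trivial with probability at most $\rho^s$. Indeed, this probability is a matrix coefficient of a product of unitaries and $s$ convolutions by $\nu$.
\end{enumerate}

\emph{Proof of (a).} There are at most $k^{5\ell}$ non-backtracking paths of length $\ell$, and they are simple. Each has at least $\ell/16$ non-trivial labels with probability at most $2^\ell p^{\ell/16}$. With probability tending to $1$, none of them does. Cut a trajectory at its visits to the leaf. All pieces except possibly the first and the last are longer than $\ell$, and a piece of length $s\ge\ell$ is covered by at most $2s/\ell$ subpaths of length $\ell$. So there are at most $n/4+2\ell$ steps with non-trivial label, and at most $2n/\ell+1$ visits. This proves (a).

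\emph{Witnesses.} A \emph{witness} is a pair $(\gamma,\tau)$, where $\gamma$ is a non-backtracking path of length at most $M$ and $\tau$ is a simple subpath with trivial label, such that either
\[|\tau|\ge M/2,\qquad\text{or}\qquad|\tau|\ge\ell/2\ \text{ and $\gamma$ is not simple.}\]
Every excursion with trivial label contains a witness. To see this, let $\gamma$ be the excursion itself if its length is at most $M$, and otherwise the subpath given by Lemma~\ref{lem:chord} for $s=M$. If $\gamma$ is simple, take $\tau=\gamma$. If not, then $|\gamma|>\ell$, and Lemma~\ref{lem:chord} for $s=\ell$ provides $\tau$.

We will prove the following for a constant $R$ independent of $\ell$.
\begin{quote}
$(*)$ With probability tending to $1$, for every sequence of turns defining trajectories of length $2M$, at most $R$ of these trajectories contain a witness.
\end{quote}
This implies (b). Indeed, we may assume that $2n>\ell$, since otherwise there are no excursions. Extending the word if necessary, consider the time intervals $[iM,(i+2)M]$ for $0\le i<2n/M$. There are at most $4n/\ell$ of them, and each witness lies in one. In each interval a trajectory has at most $4K$ witnesses occupying disjoint sets of steps. So there are at most $16KRn/\ell\le\delta n$ excursions with trivial label.

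\emph{Two first moment bounds.} Fix a sequence of turns as in $(*)$, and let $(\gamma_i,\tau_i)$, $i=1,2,\ldots$, be witnesses in its trajectories. Let $U_i$ be the subgraph $\gamma_1\cup\dots\cup\gamma_i$, let $U_0=\emptyset$, and denote the Euler characteristic by $\chi$. Call the list of witnesses \emph{independent} if for each $i$ one of the following holds:
\begin{enumerate}[(i)]
\item $\gamma_i$ is disjoint from $U_{i-1}$;
\item $\gamma_i$ meets $U_{i-1}$, and $\chi(U_i)<\chi(U_{i-1})$;
\item $\gamma_i$ meets $U_{i-1}$, and $\tau_i$ has at least $\epsilon\ell$ edges outside $U_{i-1}$.
\end{enumerate}

We count independent lists of length $r$ by exposing the paths and their labels one after another. Suppose that $U_{i-1}$ has been exposed. The next witness is determined by the time intervals of $\gamma_i$ and $\tau_i$, together with one half-edge of $\gamma_i$ and the time at which it is used. This gives $N\ell^{O(1)}$ choices in case (i). In the other cases there are $\ell^{O(1)}$ choices, since the half-edge can be taken at a vertex of $U_{i-1}$.

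Expose $\gamma_i$ in both directions from this half-edge. By (E1), the probability that some new edge leads to a vertex already seen is at most $\ell^{O(1)}/N$. This event must occur in case (ii), and also in case (i) if $\gamma_i$ is not simple. Together with (E2), this bounds the expected number of choices for the next witness in the three cases by
\[\ell^{O(1)}\bigl(N\rho^{M/2}+\rho^{\ell/2}\bigr)\le\ell^{O(1)}\rho^{\ell/2},\qquad\ell^{O(1)}/N,\qquad\ell^{O(1)}\rho^{\epsilon\ell}.\]
For large $\ell$ the sum is at most $\rho^{\epsilon\ell/2}$. There are at most $k^{2M}$ sequences of turns, and $k^{2M}\rho^{\epsilon\ell r/2}\to0$. So with probability tending to $1$ none of them has an independent list of length $r$.

Call a witness $(\gamma,\tau)$ \emph{nearly periodic} if, after deleting at most $3\epsilon\ell$ edges at each end of $\gamma$, its sequence of turns has a period at most $\epsilon\ell$. There are at most $\ell^{O(1)}k^{7\epsilon\ell}$ possibilities for the turns of such a path. By the estimate for case (i), the expected number of nearly periodic witnesses is at most $\ell^{O(1)}k^{7\epsilon\ell}\rho^{\ell/2}$. So with probability tending to $1$ there are none.

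\emph{Proof of $(*)$.} Assume both conclusions. Fix a sequence of turns, take a maximal independent list, and let $U$ be the union of its fewer than $r$ paths. Let $(\gamma,\tau)$ be any witness in the trajectories. By maximality, $\gamma$ meets $U$, we have $\chi(U\cup\gamma)=\chi(U)$, and $\tau$ has fewer than $\epsilon\ell$ edges outside $U$.

Thus $U\cup\gamma$ is obtained from $U$ by attaching trees, each at one vertex. Since $\gamma$ does not backtrack, its steps in $U$ form a subpath $\gamma^\circ$, of length at least $\ell/2-\epsilon\ell$. If $\gamma^\circ$ is simple, then so is $\gamma$. Let $\gamma'$ be the smallest subpath of $\gamma$ containing $\gamma^\circ$ and $\tau$. Then $(\gamma',\tau)$ is a witness, and $\gamma'$ extends $\gamma^\circ$ by fewer than $\epsilon\ell$ edges.

Put $h=\lfloor\epsilon\ell\rfloor$, and call the multiples of $h$ \emph{marked times}. Partition the vertices of $U$ into a bounded number of sets of diameter at most $h$. The \emph{signature} of a witness lists the marked times in the time interval of $\gamma^\circ$ and, for each of them, the set of the partition in which $\gamma^\circ$ is at that time. The number of signatures is bounded by a constant $R$ independent of $\ell$.

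Suppose that witnesses on two different trajectories have the same signature. Restrict both paths to the interval between the first and last marked times of the signature, which is longer than $10h$. Lift them to geodesics in the universal cover of their component of $Y$, with starting points at distance at most $h$. At the next marked time the lifts are within distance $3h$, and their projections are within distance $h$. Since the girth exceeds $4h$, the lifts are in fact within distance $h$. By induction this also holds for their final points.

The two geodesics therefore share a segment, which they cross in the same direction, and which omits at most $h$ edges at each end of each of them. They cross it with a time shift $\Delta$, where $|\Delta|\le h$. We have $\Delta\ne0$ because the trajectories are different. All trajectories make the same turn at any given time, so the turns along the segment have period $|\Delta|$. The path $\gamma'$ extends this segment by at most $2h+\epsilon\ell$ edges at each end. Hence $(\gamma',\tau)$ is nearly periodic, a contradiction. This proves $(*)$.
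\end{proof}

\subsection{The group and its orbits}

Put $A_1=\Z/3\Z$ and $\delta_j=2^{-j-2}$. Given $A_j$, let $X_j$, $o_j$, $\phi_j$, $C_j$ be provided by Proposition~\ref{pr:graph} for $\delta=\delta_j$. Free groups are residually finite $3$-groups. So there is an epimorphism $\pi_j\colon F\to A_{j+1}$ onto a finite $3$-group whose kernel has no non-trivial element of length at most $2|X_j|/\delta_j$.

Define actions of the groups $A_j*D$ on $X_j\times X_{j+1}\times\cdots$ by the recursive rules
\[a(xy)=(ax)y,\qquad d(xy)=(dx)\,d|_x(y),\]
where $a\in A_j$, $d\in D$, $x\in X_j$, and the \emph{section} $d|_x\in A_{j+1}*D$ is given by
\[d|_x=\begin{cases}d&\text{if $x=o_j$,}\\ \pi_j\bigl(\phi_j(dx)^{-1}\phi_j(x)\bigr)&\text{otherwise.}\end{cases}\]
These are actions because $(d'd)|_x=d'|_{dx}d|_x$. The group $D$ fixes $\omega_j=o_jo_{j+1}\ldots$. Let $G$ be the image of $A_1*D$ in the group of homeomorphisms of $\X=\prod_jX_j$. It acts by automorphisms on the rooted tree of finite prefixes.

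The section of a reduced word at $x$ can be read from the trajectory of $x$. Every visit to the leaf contributes the corresponding letter of $D$. Between two consecutive such letters stands an element of $A_{j+1}$ conjugate to the image under $\pi_j$ of the label of the excursion.

\begin{proof}[Proof of Theorem~\ref{th:group}(a) and (b)]
Every finite subset of $[[H]]$ lies in the finite group of permutations of the prefixes of some fixed length. So $[[H]]$ is locally finite. The sections of $d\in D$ along any ray other than $\omega_1$ are eventually trivial, so $\Sigma(d)\subset\{\omega_1\}$. Hence every $g\in G$ has a finite singular set, and its sections along any ray $x$ are eventually equal to a fixed element of $D$. If $g$ fixes $x$, this element determines the germ. So the groups of germs are finite.

Generate $A_1*D$ by $A_1\cup D$, and $A_{j+1}*D$ by $D$ and the images of the four elements of length one in $F$. By Proposition~\ref{pr:graph}(a), an element of length $r$ in $A_j*D$ has sections of length at most $r/2+C_j$. So the sections on level $j$ of an element $g$ of length at most $r$ have length at most $2^{-j}r+C_j'$, for a constant $C'_j$. The point $g(x)$ is determined by its first $j$ coordinates and by the section of $g$ at the first $j$ coordinates of $x$. Therefore
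\[\sup_{x\in\X}|B(x,r)|\le|X_1|\cdots|X_j|\,(|D|+4)^{2^{-j}r+C'_j}\]
for every $j$, which proves (b).
\end{proof}

\subsection{Non-amenability}

Fix non-trivial elements $a_1,\ldots,a_T\in A_1$. For $d_1,\ldots,d_T\in D$ put
\[w=d_Ta_T\cdots d_1a_1,\qquad p_t=(a_td_{t-1}\cdots d_1a_1)^{-1}(\omega_1).\]
The point $p_t$ depends only on $d_1,\ldots,d_{t-1}$.

\begin{lemma}\label{lem:blocks}
If $w=1$ in $G$, then $\{1,\ldots,T\}$ has a partition into at least $T/4$ blocks with the following properties.
\begin{enumerate}[(i)]
\item On each block $p_t$ is constant, and the product of the $d_t$ is trivial.
\item Of any two blocks with the same value of $p_t$, one has no element of the other between its minimum and its maximum.
\end{enumerate}
\end{lemma}

\begin{proof}
We alternately reduce words and pass to their sections. In round $j$ we have, for every $v\in X_1\times\dots\times X_{j-1}$, a word
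\[w_v=b_ne_n\cdots b_1e_1b_0,\qquad b_i\in A_j,\quad e_i\in D,\]
representing the section of $w$ at $v$. Each letter $e_i$ carries a block of indices and equals the product of the $d_t$ over this block. All indices in the block of $e_i$ are smaller than those in the block of $e_{i+1}$. Finally, for $t$ in the block of $e_i$,
\begin{equation}\label{eq:point}
p_t=v\,(b_{i-1}e_{i-1}\cdots e_1b_0)^{-1}(\omega_j).
\end{equation}
We start with the word $w$ and singleton blocks.

A \emph{defect} is a trivial letter $b_i$ with $0<i<n$. We reduce the words by two operations. If $e_i=1$, we delete it, multiply its neighbors and \emph{retire} its block. This creates at most one defect. If $b_i$ is a defect, we replace $e_{i+1}b_ie_i$ by one letter and \emph{merge} the two blocks. This removes one defect. Both operations preserve the properties above, since $D$ fixes $\omega_j$.

When all the words are reduced, we pass to the sections $w_{vx}$, $x\in X_j$. Each $e_i$ goes, with its block, to exactly one section, and \eqref{eq:point} is preserved. Defects in the sections of $w_v$ come from excursions whose label lies in $\ker\pi_j$. By Proposition~\ref{pr:graph}(b), at most $\delta_jn$ of these have trivial label. The others are longer than $2|X_j|/\delta_j$. The total length of the trajectories is $2n|X_j|$, so there are at most $\delta_jn$ of them too. Altogether, passing to sections creates at most $\sum_j2\delta_jT=T/2$ defects.

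Let $j$ be so large that distinct points $p_t$ have distinct prefixes of length $j-1$. By \eqref{eq:point}, each $b_i$ with $0<i<n$ then fixes $o_j$, and so is trivial. Hence a reduced word $w_v$ has at most one letter from $D$. But $w_v$ acts trivially, and a non-trivial element of $D$ cannot act on $X_j$ as an element of $A_j$, because it fixes $o_j$ and moves the other points. So all blocks have been retired.

Let $B$ be the number of retired blocks. There have been $T-B$ merges, each of which removed a defect. So $T-B\le B+T/2$, that is, $B\ge T/4$. Property (i) holds by construction. For (ii), take the block that was retired first. At that moment the indices of the other block were carried by other letters of the same word, by \eqref{eq:point}. Hence none of them lies between the minimum and the maximum of the first block.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:group}(c)]
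We count the sequences $(d_t)$ with $w=1$. For each of them choose a partition as in Lemma~\ref{lem:blocks}. Record, for every $t$, whether it is first and whether it is last in its block. Record also the values $d_t$ for the at most $3T/4$ indices that are not last.

This record determines the sequence. Suppose that we know $d_1,\ldots,d_{t-1}$ and the restriction of the partition to $\{1,\ldots,t-1\}$. Then we know $p_1,\ldots,p_t$. If $t$ is not first, then by (ii) it belongs to the most recently started unfinished block with the point $p_t$. If $t$ is last, then $d_t$ is determined by (i); otherwise it was recorded. So there are at most $4^T|D|^{3T/4}$ such sequences. For independent uniform $d_t$ this gives
\[\mathbb{P}(w=1)\le4^T|D|^{-T/4}=2^{-T}.\]

Let $\mu$ be the law of $dad'$, where $d,d'\in D$ and $a\in A_1\setminus\{1\}$ are independent and uniform. This measure is symmetric, and $\mu^{*T}$ is the law of $d_Ta_T\cdots d_1a_1d_0$ with independent uniform letters. Conjugating by $d_0$ and conditioning on the $a_t$, we get $\mu^{*T}(1)\le2^{-T}$. By Kesten's criterion~\cite{Kesten}, $G$ is not amenable.

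Finally, we use \cite[Theorem~3.3]{Nek}. If a group of automorphisms of a locally finite rooted tree has a non-abelian free subgroup, then either some such subgroup has a free orbit on the boundary, or some group of germs contains a non-abelian free group. For $G$ the first alternative is excluded by (b), and the second by (a).
\end{proof}

\end{document}
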